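\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[colorlinks]{hyperref}

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}

\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\cH}{\mathcal H}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cC}{\mathcal C}
\newcommand{\cL}{\mathcal L}
\newcommand{\cU}{\mathcal U}
\newcommand{\GL}{\mathsf{GL}}
\newcommand{\Sp}{\mathsf{Sp}}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Area}{Area}

\begin{document}

\title{A local--global principle for periodic foliations}
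\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine which periodic foliations occur in a family of translation surfaces cut out by rational linear equations and not consisting of torus covers: they are those of the orbit closure of the family that pass a congruence test, and each one that occurs does so densely. As applications, we find cyclic interval exchanges satisfying linear restrictions and show that every shape of fullerene is a limit of fullerenes with a single zigzag.
\end{abstract}

\maketitle

\section{Introduction}

Let $\pi$ be an irreducible permutation of $n$ letters and let $a\in\ZZ_{>0}^n$. Cut a row of $a_1+\dots+a_n$ objects into blocks of sizes $a_1,\dots,a_n$ and rearrange the blocks according to $\pi$. The resulting permutation $f_a$ is a \textbf{discrete interval exchange}; it shifts the $i$th block by
\[\delta_i(a)=\sum_{\pi(j)<\pi(i)}a_j-\sum_{j<i}a_j .\]
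The cycles of $f_a$ are the components of the multicurve with weights $a$ on a train track determined by $\pi$. We call $a$ \textbf{cyclic} if there is only one.

For $n=2$, the cyclic vectors are the primitive ones. Arnold asked how common they are for $n=3$ \cite[Problem 2002-8]{Arn}, and this was answered by Pak and Redlich \cite{PR}. In general, they make up a definite proportion of the integer points of every open cone \cite{DGZZ1,DGZZ2}, as do simple closed curves among all multicurves \cite{Mir}. These results are proved by comparing integer points with Lebesgue measure, so they are silent about the following.

\begin{question}\label{q}
Which rational subspaces $V\subset\RR^n$ contain cyclic vectors, and where in $V$ are they?
\end{question}

This is the arithmetic counterpart of the question, studied by Dynnikov and Skripchenko \cite{DS}, of which rational subspaces contain minimal interval exchanges.

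Recall that $b\in\RR^n$ is a \textbf{suspension vector} if $\sum_{i\le k}b_i>0>\sum_{\pi(i)\le k}b_i$ for $1\le k<n$. A positive vector $a$ and a suspension vector $b$ define a translation surface $X(a,b)$ \cite{Veech}.

\begin{theorem}\label{thm:iet}
Let $V\subset\RR^n$ be a rational subspace that contains a positive vector and a suspension vector, and suppose $\dim\delta(V)\ge3$.
\begin{enumerate}
\item If $f_a$ has exactly $k$ cycles for one $a\in V\cap\ZZ^n_{>0}$, then the rays through such vectors are dense in $V\cap\RR^n_{>0}$.
\item Suppose $\delta$ is invertible, so that $n=2g$ is even. If $V$ has codimension at most $g-2$ and some $X(a,b)$ with $a,b\in V$ has no involution with derivative $-I$, then the rays through cyclic vectors are dense in $V\cap\RR^n_{>0}$.
\end{enumerate}
\end{theorem}

Linear restrictions also arise from rotational holonomy. A \textbf{fullerene} is a trivalent polyhedron all of whose faces are pentagons or hexagons. A \textbf{zigzag} is a closed edge path that turns alternately left and right, and a fullerene with only one zigzag is a \textbf{z-knot}. Deza, Dutour, and Fowler enumerated these up to $74$ vertices; the smallest has $34$ \cite{DDF}. Making the triangles of the dual triangulation equilateral gives a flat metric on the sphere with twelve cone points of angle $5\pi/3$. Following Thurston \cite{Th}, we call such a metric, up to scale, a \textbf{shape}.

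\begin{theorem}\label{thm:ful}
The z-knots are dense in the space of shapes.
\end{theorem}

Both statements are instances of a local--global principle. Let $\cN$ be a connected family of translation surfaces defined by rational linear equations on periods. Its closure $\cM$ in the stratum is an affine invariant subvariety, which may have much larger dimension. When the real parts of the periods of a surface are integers, its vertical foliation is periodic. The \textbf{type} of the surface records, among other things, the widths of the vertical cylinders and the way they are glued.

\begin{theorem}\label{thm:intro}
Suppose that the surfaces of $\cN$ are not all torus covers. A type that occurs in $\cM$ occurs in $\cN$ if and only if, for every $N$, it has a representative whose real periods satisfy the equations of $\cN$ modulo $N$. In this case it occurs densely in $\cN$, up to scale.
\end{theorem}

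The precise formulation is Theorem \ref{thm:main}.

We prove it by removing the equations one at a time. The horocycle orbit of a square-tiled surface in $\cN$ is a circle in the torus of twists of its horizontal cylinders, and this circle stays in $\cN$. But if the circumferences of the cylinders are coprime, then by the Chinese remainder theorem the circle passes through \emph{every} integer point of the torus. The integer points of $\cN$ therefore realize the same types as many integer points of a larger family. Most of the work goes into showing that this enlargement can continue until we reach $\cM$ (Proposition \ref{prop:escape}), and that the coprimality conditions collected on the way can be met (Proposition \ref{prop:descent}).

\begin{remark}
We do not obtain an asymptotic count; the points we construct are very sparse. Also, some hypothesis such as the existence of a suspension vector is needed in Theorem \ref{thm:iet}. Suppose that $V$ is isotropic for the intersection form (the ``rich'' case of \cite{DS}) and $a\in V$ is cyclic. Then the closed leaves of $a$ have zero period throughout $V$, so they persist near $a$, and the ray through $a$ is isolated among cyclic rays.
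\end{remark}

\subsection{Context: cylinder deformations}
Wright showed that parallel cylinders can be twisted, one equivalence class at a time, without leaving an orbit closure \cite{Wcyl}. His proof rests on the density of an irrational line in a torus. Our argument is an arithmetic version of his: since the type of an integer point is lost in a limit, density has to be replaced by an exact statement about congruences. Coprimality of circumferences was used in this way by Hubert--Leli\`evre \cite{HL} and McMullen \cite{McM} to connect square-tiled surfaces in genus two.

When $\cN=\cM$, density of types comes from ergodicity, as in \cite{Mir,DGZZ1,DGZZ2}, and our Lemma \ref{lem:count} is a variant of those arguments. The new case is $\cN\ne\cM$. For it we need the theorems of Eskin--Mirzakhani--Mohammadi \cite{EM,EMM} and the computation of algebraic hulls by Eskin--Filip--Wright \cite{EFW}.

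\section{Linear families of flat surfaces}\label{sec:background}

This section sets up the language of leaves and types and states the results from Teichm\"uller dynamics that we use.

\subsection{Leaves}
Fix a closed oriented surface $S$ and a finite nonempty set $\Sigma\subset S$. Let $\cH$ be a stratum of \emph{marked} translation surfaces whose zeros and marked points are $\Sigma$. The pure mapping class group $\Mod$ of $(S,\Sigma)$ acts properly discontinuously on $\cH$ and commutes with $\GL_2^+\RR$. The real and imaginary parts of the periods give a local homeomorphism
\[(x,y):\cH\to H^1(S,\Sigma;\RR)^2 .\]
A \textbf{chart} is the set of surfaces on which a given triangulation is realized by saddle connections. Charts are open and $\GL_2^+\RR$-invariant, and the period map is injective on each. Once a chart is chosen, we name its surfaces by their periods. We write
\[u_s(x,y)=(x+sy,y),\qquad \bar u_s(x,y)=(x,y+sx),\qquad a_t(x,y)=(e^{-t}x,e^ty).\]
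Let $\pr$ be the projection to absolute cohomology and $\Omega$ the intersection pairing. The span of $x(X)$ and $y(X)$ is the \textbf{tautological plane} of $X$.

For a subspace $V\subset H^1(S,\Sigma;\RR)$, a \textbf{$V$-leaf} is a connected component of $\{X\in\cH: x(X),y(X)\in V\}$. It is a $\GL_2^+\RR$-invariant manifold, locally modeled on $V\times V$. The leaf is \textbf{rational} if $V$ is spanned by $V_\ZZ=V\cap H^1(S,\Sigma;\ZZ)$. A rational leaf consists of torus covers exactly when $\dim\pr(V)=2$.

By \cite{EM,EMM}, there are countably many $\GL_2^+\RR$-orbit closures in $\cH/\Mod$, and the preimage of each is locally a finite union of leaves. We refer to \cite{SY} for this formulation and for the treatment of finite covers. In particular, such a preimage meets any leaf either in a null set or in the whole leaf.

\begin{lemma}\label{lem:closure}
Let $\cN$ be a rational leaf. There is a rational leaf $\cM\supset\cN$ whose $\Mod$-translates form a locally finite family with union $\overline{\Mod\cdot\cN}$. Almost every point of $\cN$ has dense orbit in the image of $\cM$ in $\cH/\Mod$.
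\end{lemma}

\begin{proof}
We argue as for twist tori in \cite[\S4.2]{CF}. By countability, almost every $X\in\cN$ lies only over orbit closures that contain the whole image of $\cN$. The orbit closure of such an $X$ is thus the closure of the image of $\cN$. Let $\cM\supset\cN$ be a maximal leaf in its preimage. The translates of $\cM$ are maximal as well, hence locally finite. Their union is closed, invariant, and contains $X$, so it is the entire preimage. Finally, $\cN$ contains a square-tiled surface, so $\cM$ is rational by \cite[Theorem 1.1]{Wfield}.
\end{proof}

We call $\cM$ the \textbf{closure} of $\cN$. From now on it is a $T$-leaf, $d=\dim T$, and $\Gamma<\Mod$ is its stabilizer. A point of $\cM$ is \textbf{generic} if its orbit is dense in the image of $\cM$, and \textbf{regular} if it lies on no other translate of $\cM$.

\begin{theorem}[{\cite[Theorem 2.10]{EMM}}]\label{thm:emm}
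Let $\Gamma'$ be the intersection of $\Gamma$ with a finite index subgroup of $\Mod$, and let $\nu$ be the affine probability measure on the unit area locus of $\cM/\Gamma'$. For every generic $X$ of unit area, every $r>0$, and every $f\in C_c(\cM/\Gamma')$,
\[\lim_{R\to\infty}\frac1{Rr}\int_0^R\int_0^r f(a_t\bar u_sX)\,ds\,dt=\int f\,d\nu .\]
\end{theorem}

Here the theorem is applied on a finite cover of the stratum. The orbit closure of $X$ there has the same dimension as $\cM$, which is connected, so it is the whole image of $\cM$.

For $Y\in\cM$, let $T_0\subset T$ be the $\Omega$-orthogonal complement of the tautological plane of $Y$. Set
\begin{align*}
G&=\Sp(\pr T)\ltimes\Hom(\pr T,\,T\cap\ker\pr),\\
G_0&=\Sp(\pr T_0)\ltimes\Hom(\pr T_0,\,T\cap\ker\pr).
\end{align*}
These connected algebraic groups act transitively on $T\setminus\ker\pr$ and on $T_0\setminus\ker\pr$, respectively.

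\begin{theorem}[{\cite[Theorems 1.1--1.3]{EFW}}]\label{thm:efw}
The image of $\Gamma$ in $\GL(T)$ is Zariski dense in $G$. Moreover, there are finitely many proper affine invariant subvarieties of the image of $\cM$ such that, for any regular square-tiled $Y\in\cM$ lying over none of them, the affine automorphisms of $Y$ fixing $\Sigma$ act on $T_0$ as a Zariski dense subgroup of $G_0$.
\end{theorem}

The second assertion is stated in \cite{EFW} as an equality of algebraic hulls up to finite index and compact factors. This gives the form above because the algebraic hull of a closed orbit is the Zariski closure of its affine group, and $G_0$ is generated by unipotent one-parameter subgroups.

\subsection{Types}
If $x(X)$ is an integer class, then $X$ is a union of vertical cylinders of integer widths. The vertical measured foliation does not change, up to isotopy, along a path on which $x$ is constant: within a chart, the piecewise affine maps between such surfaces preserve $dx$.

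\begin{definition}
Two surfaces in $\cM$ with $x\in T_\ZZ$ have the same \textbf{type} if one is joined to a $\Gamma$-translate of the other by a path in $\cM$ along which $x$ is constant. The classes $x(X)$ of the surfaces of type $\tau$ form a $\Gamma$-orbit, denoted $O_\tau\subset T_\ZZ$.
\end{definition}

The type determines the vertical measured foliation up to homeomorphism, and in particular the total width of the vertical cylinders.

A \textbf{box} in a $V$-leaf is a subset of the leaf which lies in a chart and whose periods fill out a product $K\times K'$ of open convex cones in $V$. Every point lies in boxes with arbitrarily narrow cones. When the leaf is contained in $\cM$, each $v\in K\cap V_\ZZ$ has a well-defined \textbf{type in the box}, namely that of $(v,y)$ for any $y\in K'$.

\section{Twist tori}\label{sec:twist}

In this section we show that a rational leaf which is not its own closure can always be left by twisting a suitable family of cylinders.

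\subsection{Classes of cylinders}
Let $X$ lie in a $V$-leaf and be periodic in some direction. Orient the core curves of the cylinders consistently, and let $\eta$ be the constant unit $1$-form vanishing in this direction, with sign chosen so that $\eta=dy$ in the horizontal case. To a cylinder $C$ with core curve $\gamma$ and circumference $|\gamma|$ we attach the functional
\[\varphi_C(u)=u(\gamma)/|\gamma| .\]
It factors through $\pr$, and its restriction to the tautological plane is nonzero and independent of $C$. Two cylinders are in the same \textbf{$V$-class} if their functionals agree on $V$, equivalently, if they are proportional on $V$.

For a union $\cC$ of cylinders, the form $1_\cC\,\eta$ is closed and defines the \textbf{twist} $\sigma_\cC\in H^1(S,\Sigma;\RR)$. If $\cC$ is horizontal, then applying $u_t$ to $\cC$ alone adds $t\sigma_\cC$ to $x$ and fixes $y$. If $\cC$ is a $V$-class containing $C$, then
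\begin{equation}\label{eq:pair}
\Omega(u,\sigma_\cC)=\Area(\cC)\,\varphi_C(u)\qquad\text{for all }u\in V .
\end{equation}

\begin{theorem}[{\cite[Theorems 5.1 and 1.10]{Wcyl}}]\label{thm:wright}
The twist of every $T$-class on a surface of $\cM$ lies in $T$. There is a horizontally periodic surface in $\cM$ whose core curves span a subspace of $T^*$ of dimension $\frac12\dim\pr(T)$.
\end{theorem}

For $V\subset T$, each $V$-class is a union of $T$-classes, so its twist also lies in $T$.

\begin{lemma}\label{lem:dehn}
Let $X\in\cM$ be horizontally periodic with cylinders of integer heights, and let $\cC$ be a union of $T$-classes. If $s$ is an integer multiple of the circumference of each cylinder of $\cC$, then applying $u_s$ to $\cC$ yields a $\Gamma$-translate of $X$.
\end{lemma}

\begin{proof}
Each cylinder is sheared by a whole number of turns, so the new surface is $\psi X$ for a Dehn multitwist $\psi$. If $\cC_j$ are the $T$-classes in $\cC$ and $\varphi_j$ are their functionals, then
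\begin{equation}\label{eq:transv}
\psi u=u+s\sum_j\varphi_j(u)\,\sigma_{\cC_j}\qquad\text{for all }u\in T .
\end{equation}
Hence $\psi T=T$ by Theorem \ref{thm:wright}. The shearing path has periods in $T$, so $\psi X\in\cM$. Thus $\psi\cM$ is a $T$-leaf meeting $\cM$, and $\psi\in\Gamma$.
\end{proof}

\subsection{A test surface}
We will compare a leaf with one square-tiled surface that has periodic directions in general position.

\begin{lemma}\label{lem:test}
Suppose $\dim\pr(T)>2$. There is a regular square-tiled $Y\in\cM$, with tautological plane $E$, that has the following property. For any subspaces $E\subset V'\subsetneq T$ and $\pr(E)\subsetneq W\subset\pr(T)$, there is a non-vertical periodic direction on $Y$ with $T$-classes $\cC_1,\dots,\cC_k$, $k\ge2$, such that
\begin{enumerate}
\item their functionals $\varphi_1,\dots,\varphi_k$ have distinct restrictions to $W$, and
\item $\sigma_{\cC_j}\notin V'$ whenever $\varphi_j|_{T_0}\ne0$.
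\end{enumerate}
\end{lemma}

\begin{proof}
By Theorem \ref{thm:wright}, some surface in $\cM$ has two horizontal cylinders whose core curves are independent in $T^*$. Perturb $y$ to a rational class that still vanishes on both curves. Near this surface, the non-regular points and the exceptional subvarieties of Theorem \ref{thm:efw} have $x$ in finitely many proper subspaces of $T$; perturb $x$ to a rational class outside them. Rescaling gives a regular square-tiled $Y$ to which Theorem \ref{thm:efw} applies and which has $k\ge2$ horizontal $T$-classes. Denote their functionals and twists by $\varphi_j^0$ and $\sigma_j^0$.

An affine automorphism acting on $T$ by $A$ carries the horizontal direction to a periodic direction whose functionals and twists are, up to common factors, $\varphi^0_j\circ A$ and $A^{-1}\sigma^0_j$. As $A$ preserves $E$ and $T_0$, it is enough to arrange that
\[\varphi^0_1(A\,x(Y))\ne0,\qquad (\varphi^0_i-\varphi^0_j)|_{AW}\ne0\ \ (i\neq j),\qquad A^{-1}\sigma^0_j\notin V'\ \ (\varphi^0_j|_{T_0}\ne0).\]
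These are Zariski open conditions on the identity component $H$ of the Zariski closure of the affine group. Since $H$ is irreducible, we need only check that each holds somewhere on $H$.

The first holds at the identity. For the others, recall that the image of $H$ in $G_0$ is Zariski dense. The functional $\varphi^0_i-\varphi^0_j$ vanishes on $E$ but not on $T$, and $W\cap\pr(T_0)\ne0$, so the second condition holds somewhere by transitivity of $G_0$. If $\varphi^0_j|_{T_0}\neq0$, then by \eqref{eq:pair} the $T_0$-component of $\sigma^0_j$ is not in $\ker\pr$. By transitivity again, it can be moved off the proper subspace $V'\cap T_0$ of $T_0$.
\end{proof}

\subsection{Leaving the leaf}
The difficulty in the next statement is that a $V$-class may contain very long cylinders, which cannot be seen on a nearby test surface. We rule them out by convexity.

\begin{proposition}\label{prop:escape}
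Let $\cN$ be a rational $V$-leaf with closure $\cM$, where $\dim\pr(V)\ge3$ and $V\ne T$. Let $\cU\subset\cN$ be nonempty and open, and let $Z\subset V$ be a finite union of subspaces of codimension two. Then there is a surface in $\cU$ with $y$ rational and not in $Z$ that has a horizontal $V$-class whose twist is not in $V$.
\end{proposition}

\begin{proof}
Suppose not. Choose a generic $X\in\cU$ and $\varepsilon>0$ so that $\bar u_sX\in\cU$ for $|s|<2\varepsilon$. Let $Y$ be the surface from Lemma \ref{lem:test}, rescaled to have the area of $X$. By Theorem \ref{thm:emm}, there are $t_n\to\infty$, $s_n\in[0,\varepsilon]$, and $\psi_n\in\Gamma$ with
\[Y_n:=\psi_na_{t_n}\bar u_{s_n}X\to Y .\]
Set $V_n=\psi_nV$, and pass to a subsequence so that $V_n\to V'$ and $\pr(V_n)\to W$ in the appropriate Grassmannians. Since $V_n$ contains the tautological plane of $Y_n$, we have $E\subset V'\subsetneq T$ and $\pr(E)\subsetneq W$. Take the direction provided by Lemma \ref{lem:test}.

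Number its classes so that $\varphi_1|_W$ is an extreme point of the convex hull of the $k\ge2$ distinct points $\varphi_j|_W$. It then differs from their area-weighted average, which by \eqref{eq:pair} is $\Omega(\cdot,\eta)/\Area(Y)$. This average agrees with $\varphi_1$ on $E$ and vanishes on $T_0$. Therefore $\varphi_1|_{T_0}\ne0$, and so
\begin{equation}\label{eq:out}
\sigma_{\cC_1}\notin V' .
\end{equation}

For large $n$, the cylinders of $\cC_1$ persist on $Y_n$ and remain parallel. Their slope $k_n$ is bounded, because the direction on $Y$ is not vertical. The corresponding cylinders are horizontal on $X_n=\bar u_{s_n'}X$, where $s_n'=s_n-e^{-2t_n}k_n$, and $X_n\in\cU$ for large $n$. That they be horizontal is the condition that $y$ lie in a rational hyperplane of $V$. We may therefore perturb $X_n$ in $\cU$, keeping them horizontal, so that $y$ is rational and not in $Z$. Make the perturbations so small that the corresponding perturbations of $Y_n$, which we give the same name, still converge to $Y$.

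Now $Y_n$ is periodic in the direction of $\cC_1$. Let $\cC^{(n)}$ be the $V_n$-class containing the cylinders of $\cC_1$, and let $\sigma_n$ be its twist. A linear map scales the heights of parallel cylinders by a common factor, so our assumption gives $\sigma_n\in V_n$.

Identify $Y_n$ with $Y$ by piecewise affine maps whose derivatives tend to the identity. Along a subsequence, the indicator functions of $\cC^{(n)}$ converge weak-$*$ in $L^\infty$ to a function $0\le f\le1$, and $f=1$ on $\cC_1$. The closed forms defining $\sigma_n$ have uniformly Lipschitz local primitives, which converge uniformly to primitives of $f\eta$. Hence $f\eta$ is closed and $\sigma_n\to[f\eta]\in V'$. In particular, $f$ is constant along almost every closed leaf. Setting $A_j=\int_{\cC_j}f\ge0$, we obtain
\[\Omega(u,[f\eta])=\sum_jA_j\varphi_j(u)\qquad\text{for all }u\in T .\]
On the other hand, \eqref{eq:pair} holds for $\cC^{(n)}$ on $\pr(V_n)$. Passing to the limit,
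\[\sum_jA_j\,\varphi_j|_W=\Big(\sum_jA_j\Big)\varphi_1|_W .\]
Since $\varphi_1|_W$ is extreme and the $\varphi_j|_W$ are distinct, $A_j=0$ for all $j\ne1$. Thus $[f\eta]=\sigma_{\cC_1}$, contradicting \eqref{eq:out}.
\end{proof}

\section{Integer points in the closure}\label{sec:closure}

Fix a type $\tau$. Here we establish the two facts about its representatives in $\cM$ that the induction requires. For a finite set $F$ of primes, put $\ZZ_F=\prod_{p\in F}\ZZ_p$ and $V_F=V_\ZZ\otimes\ZZ_F$. Let $\overline O_F$ be the closure of $O_\tau$ in $T_F$.

\begin{lemma}\label{lem:open}
The set $\overline O_F$ is open in $T_F$.
\end{lemma}

\begin{proof}
Let $w=(w_p)\in\overline O_F$. The greatest common divisor of the absolute periods is a nonzero constant on $O_\tau$, so $\pr(w_p)\neq0$ for each $p\in F$. By \eqref{eq:transv}, applied to one $T$-class on a square-tiled surface, some element of $\Gamma$ acts as a transvection $u\mapsto u+\varphi(u)\sigma$. Here $\pr(\sigma)\ne0$, and $\varphi$ is a nonzero multiple of $\Omega(\cdot,\sigma)$.

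Consider the conditions on $(A_1,\dots,A_d)\in G^d$ that the vectors $A_j\sigma$ form a basis of $T$ and that $\varphi(A_j^{-1}w_p)\ne0$ for all $j$ and $p$. Each is Zariski open and nonempty, so by Theorem \ref{thm:efw} they can be met simultaneously in $\Gamma^d$. Let $\psi_j$ be the corresponding conjugates of our transvection. The map
\[(n_1,\dots,n_d)\mapsto\psi_1^{n_1}\cdots\psi_d^{n_d}w\]
is polynomial and takes $\ZZ_F^d$ into $\overline O_F$. Its partial derivatives at $0$ are $\varphi(A_j^{-1}w)A_j\sigma$, which are independent over each $\QQ_p$. By the inverse function theorem, its image contains a neighborhood of $w$.
\end{proof}

It is important in the next lemma that the constant does not depend on the modulus. Fix a norm on $T$.

\begin{lemma}\label{lem:count}
Let $B=K\times K'$ be a box in $\cM$. There is a $c>0$ such that for every $w\in O_\tau$ and $N\ge1$, there are arbitrarily large $L$ with
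\[\#\{v\in K\cap T_\ZZ:\ |v|\le L,\ v\equiv w\bmod N,\ v\text{ has type }\tau\text{ in }B\}\ \ge\ c\,(L/N)^d .\]
\end{lemma}

\begin{proof}
All constants below depend only on $\tau$ and $B$. Fix a surface of type $\tau$, and let $\Lambda_0$ be obtained from it by letting $y$ vary in a small ball of $T$. Let $\Lambda$ be a $\Gamma$-translate of $\Lambda_0$ on which $x=w$, equipped with Lebesgue measure in $y$. Almost every point of $\Lambda$ is generic, since on a smaller orbit closure $y$ is confined to countably many proper subspaces of $T$. By proper discontinuity, each $\Gamma$-orbit meets $\Lambda$ in a bounded number of points.

Let $\Gamma'<\Gamma$ be the stabilizer of $w$ modulo $N$; its index is at most $N^d$. Fix a nonempty open set $B'$ with compact closure in $B$. Only finitely many elements of $\Gamma$ fail to move $\RR_{>0}B'$ off itself, so the unit area part of its image in $\cM/\Gamma'$ has $\nu$-measure at least $c_1N^{-d}$. Decompose $\Lambda$ into segments of $\bar u_s$-orbits and apply Theorem \ref{thm:emm} and Fatou's lemma. We find arbitrarily large $t$ for which
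\[\Lambda_t=\{X\in\Lambda:\ a_tX\in\Gamma'\cdot\RR_{>0}B'\}\]
has volume at least $c_2N^{-d}$.

For $X\in\Lambda_t$, choose measurably $\psi_X\in\Gamma'$ with $\psi_Xa_tX\in\RR_{>0}B'$, and put $v(X)=\psi_Xw$. This vector lies in $K$, is congruent to $w$ modulo $N$, and has type $\tau$ in $B$. Areas are bounded above and below on $\Lambda$ and on $B'$, so the periods of $\psi_Xa_tX$ are bounded. In particular, $|v(X)|\le c_3e^t$.

On the set where $v(X)$ takes a given value, the map $X\mapsto y(\psi_Xa_tX)$ has bounded image, bounded multiplicity, and Jacobian $e^{dt}$. That set therefore has volume at most $c_4e^{-dt}$. So $v(X)$ takes at least $(c_2/c_4)N^{-d}e^{dt}$ values, and we set $L=c_3e^t$.
\end{proof}

\section{The local--global principle}\label{sec:main}

We can now state and prove the precise form of Theorem \ref{thm:intro}.

\begin{theorem}\label{thm:main}
Let $\cN$ be a rational $V$-leaf with $\dim\pr(V)\ge3$, and let $\tau$ be a type in its closure $\cM$. The following are equivalent.
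\begin{enumerate}
\item For every $N\ge1$, the orbit $O_\tau$ meets $V_\ZZ+NT_\ZZ$.
\item Some surface of $\cN$ has type $\tau$.
\item Every box in $\cN$ contains a surface of type $\tau$.
\end{enumerate}
\end{theorem}

\subsection{The inductive statement}
A \textbf{sieve} on a rational subspace $V$ is a finite list $\cL$ of pairs $(\ell,\ell')$ of integer linear forms on $V_\ZZ$, each pair being linearly independent over $\QQ$. A vector $v\in V_\ZZ$ \textbf{passes $\cL$ outside $F$} if no prime $p\notin F$ divides both $\ell(v)$ and $\ell'(v)$ for a pair in $\cL$.

\begin{proposition}\label{prop:descent}
Let $\cN$, $V$, and $\tau$ be as in Theorem \ref{thm:main}. For every box $B=K\times K'$ in $\cN$ and every sieve $\cL$ on $V$, there is a finite set of primes $F_0$ with the following property. If $F\supset F_0$ is finite and $U$ is a nonempty open subset of $V_F$ contained in $\overline O_F$, then some $v\in K\cap V_\ZZ\cap U$ has type $\tau$ in $B$ and passes $\cL$ outside $F$.
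\end{proposition}

\begin{proof}[Proof of Theorem \ref{thm:main} given Proposition \ref{prop:descent}]
Clearly (3) implies (2), and (2) implies (1). Assume (1). By compactness, $V_F\cap\overline O_F$ is nonempty for every $F$, and by Lemma \ref{lem:open} it is open in $V_F$. Applying the proposition to this set and the empty sieve gives (3).
\end{proof}

\subsection{Proof of the proposition}
We keep $\cM$ fixed and induct on $\dim T-\dim V$.

\begin{proof}[The case $V=T$]
This is the simplest case of Ekedahl's sieve \cite{Ek}. Let $c$ be given by Lemma \ref{lem:count}, and let $F_0$ consist of the primes up to some $P$. Take $P$ large enough that every pair in $\cL$ is independent modulo each $p>P$. Given $F$ and $U$, choose $w\in O_\tau\cap U$ and an integer $N$ with all prime factors in $F$ so that $w+NT_F\subset U$.

Fix a pair $(\ell,\ell')$. We bound the number of $v\equiv w\bmod N$ with $|v|\le L$ for which some $p\notin F$ divides $\ell(v)$ and $\ell'(v)$. If $p\le L/N$, then these $v$ lie in $p^{d-2}$ residue classes modulo $Np$. There are thus at most $C(L/N)^dp^{-2}$ of them, where $C$ depends only on the norm and on $T_\ZZ$. The vectors with $\ell(v)=\ell'(v)=0$ number $O(L^{d-1})$. For the rest we must have $p=O(L)$, and each such $p$ accounts for $O(L^dp^{-2})$ vectors. Hence the primes $p>L/N$ contribute $o(L^d)$ in total.

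Altogether, at most $C|\cL|P^{-1}(L/N)^d+o(L^d)$ vectors fail to pass $\cL$ outside $F$. Taking $P>C|\cL|/c$, a choice that does not depend on $N$, Lemma \ref{lem:count} provides the required $v$.
\end{proof}

\begin{proof}[The inductive step]
Suppose $V\ne T$.

\medskip\noindent\emph{A larger leaf.}
Rotating $B$ by a right angle gives the box $(-K')\times K$ in the same chart. Apply Proposition \ref{prop:escape} to this box, with $Z$ the union of the common kernels of the pairs in $\cL$. After rescaling $y$, we obtain $v_0\in K\cap V_\ZZ$ not in $Z$ and a horizontal $V$-class $\cC$ whose twist $\sigma$ is not in $V$.

The surfaces $(v_1,v_0)$ with $v_1\in-K'$ all have the same horizontal cylinders, with the same integer heights and the same $V$-classes. In particular $\sigma$ is an integer class which does not depend on $v_1$. Let $X(v_1,t)$ be obtained from $(v_1,v_0)$ by applying $u_t$ to $\cC$. Its periods are $(v_1+t\sigma,v_0)$. Set
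\[V^+=V\oplus\RR\sigma\subset T .\]
The $V^+$-leaf $\cN^+$ containing $\cN$ is rational, has closure $\cM$, and contains each $X(v_1,t)$. Define linear surjections $q_0,q_1:V^+\to V$ by
\[q_0(v_1+t\sigma)=v_1,\qquad q_1(v_1+t\sigma)=v_1+tv_0 .\]

Since $v_0\notin Z$, the polynomial
\[\Delta(v_1)=\prod_{(\ell,\ell')\in\cL}\big(\ell(v_1)\ell'(v_0)-\ell'(v_1)\ell(v_0)\big)\]
is not identically zero on $V$. Choose a surface $X(v_1,0)$ with $\Delta(v_1)\neq0$ and a box $B^+$ around it in $\cN^+$, with first factor $K^+$. If $K^+$ is narrow enough, then for every $v_1+t\sigma\in K^+$ we have $v_1\in-K'$, $\Delta(v_1)\ne0$, and $X(v_1,t)\in B^+$. Indeed, these conditions are open and are preserved by scaling $(v_1,t)$.

\medskip\noindent\emph{A larger sieve.}
Number the $V$-classes $0,\dots,r$, so that $\cC$ has number $0$. The circumference of the $i$th cylinder of $(v_1,v_0)$ has the form
\[m_i=c_i\lambda_{j(i)}(v_1),\]
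where $j(i)$ is the number of its class, $c_i$ is a positive integer, and $\lambda_0,\dots,\lambda_r$ are pairwise independent integer forms on $V_\ZZ$. Let $D$ be the index of $V_\ZZ\oplus\ZZ\sigma$ in $V^+_\ZZ$. Let $\cL^+$ be the sieve on $V^+$ consisting of
\begin{itemize}
\item the pullbacks by $Dq_0$ and by $Dq_1$ of the pairs in $\cL$, and
\item the pullbacks by $Dq_0$ of the pairs $(\lambda_0,\lambda_j)$ for $1\le j\le r$.
\end{itemize}
Apply the inductive hypothesis to $B^+$ and $\cL^+$. We take $F_0$ to be the resulting set of primes together with those dividing $D\prod_ic_i$.

Now let $F$ and $U$ be given. As $U$ is open, it contains a $w$ such that $\lambda_0(w)$ is nonzero in $\ZZ_p$ for each $p\in F$. Let $N$ be a product of powers of the primes of $F$, so large that $w+NV_F\subset U$ and that the valuation of $N$ at each $p\in F$ exceeds that of every $c_i\lambda_0(w)$. By Lemma \ref{lem:open},
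\[U^+=\overline O_F\cap\big(w+N(V_F\oplus\ZZ_F\sigma)\big)\]
is an open neighborhood of $w$ in $V^+_F$. By induction, there is a vector
\[v^+=v_1+t\sigma\in K^+\cap V^+_\ZZ\cap U^+\]
that passes $\cL^+$ outside $F$ and for which $X(v_1,t)$ has type $\tau$. The components $v_1$ and $t$ are integral at the primes of $F$ because $v^+\in U^+$, and at all other primes because those do not divide $D$. Moreover, $v_1\equiv w$ and $t\equiv0$ modulo $N$.

\medskip\noindent\emph{Returning to the leaf.}
Let $m$ be the part of $\lambda_0(v_1)$ that is prime to $F$. By the choice of $N$, the circumference of each cylinder of $\cC$ divides $Nm$. Since $v^+$ passes $\cL^+$, the integer $m$ is coprime to the circumference of every other cylinder. Let $\Delta'$ be the largest divisor of $\Delta(v_1)$ that is coprime to $m$. By the Chinese remainder theorem, there are arbitrarily large integers $s>0$ with
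\[s\equiv t\pmod m\qquad\text{and}\qquad s\equiv0\pmod{N\Delta'\textstyle\prod_{j(i)\ne0}m_i}.\]
Put $v=v_1+sv_0$, with $s$ large enough that $v\in K$. Then $v\equiv w$ modulo $N$, so $v\in U$.

We claim that $v$ has type $\tau$ in $B$. The surface $(v,v_0)=u_s(v_1,v_0)$ is obtained from $X(v_1,t)$ by applying $u_{s-t}$ to $\cC$ and $u_s$ to the remaining cylinders. Since $Nm$ divides $s-t$, and the remaining circumferences divide $s$, Lemma \ref{lem:dehn} shows that $(v,v_0)$ has type $\tau$. The matrix $\left(\begin{smallmatrix}1&0\\-1&s\end{smallmatrix}\right)$ lies in the connected subgroup of $\GL_2^+\RR$ that fixes $x$, and it takes $(v,v_0)$ to $(v,-v_1)\in B$. This proves the claim.

Finally, suppose a prime $p\notin F$ divides $\ell(v)$ and $\ell'(v)$ for some pair in $\cL$. Then it divides $\Delta(v)=\Delta(v_1)$, and hence divides $m$ or $\Delta'$. In the first case $v\equiv q_1(v^+)$ modulo $p$, and in the second $v\equiv q_0(v^+)$ modulo $p$. Both contradict the fact that $v^+$ passes $\cL^+$ outside $F$. So $v$ passes $\cL$ outside $F$, and the induction is complete.
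\end{proof}

\section{Applications}\label{sec:app}

It remains to deduce the first two theorems of the Introduction. Note that the implication from (2) to (3) in Theorem \ref{thm:main} can be used without knowing what $\cM$ is.

\subsection{Interval exchanges}
Veech's construction \cite{Veech} identifies $H^1(S,\Sigma;\ZZ)$ with $\ZZ^n$ and $\ker\pr$ with $\ker\delta$. The marked surface $X(a,b)$ depends continuously on $(a,b)$ and has periods $(a,b)$. For integer $a$, each cycle of $f_a$ sweeps out a vertical annulus of width one, and these annuli tile the surface. The number of cycles is thus the total width of the vertical cylinders, and depends only on the type.

\begin{proof}[Proof of Theorem \ref{thm:iet}]
Positive vectors and suspension vectors form convex cones, so the surfaces $X(a,b)$ with $a,b\in V$ fill an open subset of a single $V$-leaf $\cN$. This subset is invariant under positive diagonal matrices, hence is a union of boxes. Item (1) now follows from Theorem \ref{thm:main}.

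In item (2), $\Sigma$ is one point and $\dim T\ge\dim V\ge g+2$. Apisa and Wright proved that an affine invariant subvariety with $\dim\pr(T)\ge g+2$ is either a component of a stratum or a locus of holonomy double covers of quadratic differentials \cite[Theorem 1.1]{AW}. The hypothesis on involutions excludes double covers and hyperelliptic components. So $\cM$ lies over a non-hyperelliptic component of the stratum with a single zero. The image of $\Gamma$ is then the full stabilizer in $\Sp(2g,\ZZ)$ of the spin quadratic form $Q$ on $H^1(S;\ZZ/2)$ \cite{GR}. This group acts transitively on the primitive vectors with $Q=1$: by Witt's theorem it does so modulo $2$, and the level $2$ subgroup is transitive on the primitive vectors in each class modulo $2$.

The component contains a surface with a single vertical cylinder \cite{KZ}. Scale it to have width one, and let $\tau$ be its type. Its class $x$ is dual to the core curve, so it is primitive, and $Q(x)=1$ because the core curve has winding number zero. Hence $O_\tau$ is the set of all primitive vectors with $Q=1$. A subspace on which $Q$ vanishes is isotropic, so has dimension at most $g$. Therefore $V_\ZZ$ contains a vector with $Q=1$, and dividing by an odd integer makes it primitive. Thus $O_\tau$ meets $V_\ZZ$, and Theorem \ref{thm:main} applies.
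\end{proof}

\subsection{Fullerenes}
Let $\zeta=e^{\pi i/3}$. The holonomy cover of a flat sphere with twelve cone points of angle $5\pi/3$ is a translation surface $(S,\omega)$ with a deck transformation $\rho$ of order six, satisfying $\rho^*\omega=\zeta\omega$ and fixing the twelve zeros $\Sigma$. The space of shapes is connected, and nearby covers are parametrized by their periods in the $\zeta$-eigenspace $H_\zeta\subset H^1(S,\Sigma;\CC)$, which has complex dimension $10$ \cite{Th}. So there is a connected family $\mathcal D\subset\cH$ of marked covers, locally modeled on $H_\zeta$, that represents every such flat sphere in every rotation.

The family $\mathcal D$ lies in a $V$-leaf $\cN$, where
\[V=\ker\big((\rho^*)^2-\rho^*+1\big)\subset H^1(S,\Sigma;\RR).\]
This subspace is rational, and taking real parts is an isomorphism $H_\zeta\to V$. Since $\rho$ acts trivially on $\ker\pr$, we have $\dim\pr(V)=20$.

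\begin{proof}[Proof of Theorem \ref{thm:ful}]
Let $X\in\mathcal D$. Its group of relative periods is invariant under multiplication by $\zeta$. Hence $x(X)\in V_\ZZ$ if and only if all periods lie in
\[\{z\in\CC:\operatorname{Re}(\zeta^kz)\in\ZZ\text{ for all }k\}=\tfrac{2i}{\sqrt3}\,\ZZ[\zeta].\]
In this case, the equilateral triangulation of the plane with these vertices pulls back to a $\rho$-invariant triangulation of $X$. It descends to a triangulation of the sphere with twelve vertices of degree five and all others of degree six, which is dual to a fullerene. Conversely, every fullerene arises in this way.

A zigzag is dual to a closed straight strip of triangles. Each triangle of the sphere is crossed by six oriented strips, and exactly one of them points upward in each of its six lifts to $X$. Oriented zigzags thus correspond bijectively to the vertical strips of $X$, each of which has width one. So the number of zigzags is half the total width of the vertical cylinders, and depends only on the type of $X$.

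By \cite{DDF} there is a z-knot; let $\tau$ be the type of a corresponding surface in $\mathcal D$. Now take any $X\in\mathcal D$ and a box $B$ around it. Applying Theorem \ref{thm:main} to narrower and narrower boxes, we find $v_n\in V_\ZZ$ of type $\tau$ in $B$ and $r_n>0$ with $v_n/r_n\to x(X)$. For large $n$ there is a surface $X_n\in\mathcal D\cap B$ with $x(X_n)=v_n/r_n$, and $X_n\to X$. The surface $r_nX_n$ has type $\tau$, so it covers a z-knot, and the shapes of these z-knots converge to that of $X$.
\end{proof}

\end{document}
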